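# The Lapid–Mao formula for odd orthogonal and metaplectic groups over arbitrary number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lapid and Mao conjectured an exact formula for the Whittaker coefficients of a generic cusp form in terms of its Petersson norm and an adjoint $L$-value. We prove the conjecture for $\mathrm{SO}_{2n+1}$ and $\mathrm{Mp}_{2n}$, for every $n$ and every number field, with no hypothesis on the local components.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$. Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ be an automorphic representation of $\mathrm{GL}_{2n}(\mathbb A)$, where the $\Pi_i$ are distinct unitary cuspidal representations whose exterior square $L$-functions have a pole at $s=1$.

Automorphic descent attaches to $\Pi$ an irreducible generic cuspidal representation of the split group $\mathrm{SO}_{2n+1}(\mathbb A)$. Every globally generic cuspidal representation is isomorphic to one of these [CKPSS, GRS, JS]. If $L^S(\frac12,\Pi)\neq0$, descent also gives an irreducible generic cuspidal representation of $\mathrm{Mp}_{2n}(\mathbb A)$.

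Let $\sigma$ be either descent, with Whittaker datum $(N,\psi_N)$. For $\varphi\in\sigma$ and $\varphi^\vee\in\sigma^\vee=\bar\sigma$, put
$$\mathcal W(\varphi)=\int_{N(F)\backslash N(\mathbb A)}\varphi\,\psi_N^{-1},\qquad \mathcal W^\vee(\varphi^\vee)=\int_{N(F)\backslash N(\mathbb A)}\varphi^\vee\psi_N .$$
Let $\langle\varphi,\varphi^\vee\rangle$ be the bilinear Petersson product. All global measures are Tamagawa measures. For a sufficiently large finite set $S$ of places, put
$$\Delta^S=\prod_{i=1}^n\zeta_F^S(2i),\qquad I_S(\varphi,\varphi^\vee)=\int^{\rm st}_{N(F_S)}\langle\sigma(u)\varphi,\varphi^\vee\rangle\,\psi_N(u)^{-1}du .$$
This is the regularized integral of [LM1], recalled in §2.2, with $N(\mathcal O_S)\backslash N(F_S)$ of volume one.

**Theorem A.** For the descent to $\mathrm{SO}_{2n+1}$,
$$\mathcal W(\varphi)\mathcal W^\vee(\varphi^\vee)=2^{-k}\frac{\Delta^S}{L^S(1,\Pi,\mathrm{Sym}^2)}\,I_S(\varphi,\varphi^\vee).$$

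**Theorem B.** If $L^S(\frac12,\Pi)\ne0$, then for the descent to $\mathrm{Mp}_{2n}$,
$$\mathcal W(\varphi)\mathcal W^\vee(\varphi^\vee)=2^{-k}\frac{\Delta^S\,L^S(\frac12,\Pi)}{L^S(1,\Pi,\mathrm{Sym}^2)}\,I_S(\varphi,\varphi^\vee).$$

The Tamagawa number of $\mathrm{SO}_{2n+1}$ is $2$, so Theorem A says that the Lapid–Mao constant is $2^{k-1}$. This is Conjecture 1.2 of [LM1] for $\mathrm{SO}_{2n+1}$. Theorem B is Conjecture 1.3 of [LM1].

### Previous results

The conjecture is known for $\mathrm{GL}_n$ [LM1, SV] and for unitary groups [BPC, Mo].

For $\mathrm{Mp}_{2n}$, the case $n=1$ goes back to Waldspurger. For general $n$, Lapid and Mao reduced Theorem B to a local identity [LM2] and proved that identity over $p$-adic fields [LM3]. Ichino, Lapid and Mao proved it for real discrete series [ILM]. This gives Theorem B when $F$ is totally real and $\sigma_\infty$ is a discrete series.

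For $\mathrm{SO}_{2n+1}$, the case $n=1$ is that of $\mathrm{PGL}_2$, and Furusawa and Morimoto treated $n=2$ [FM]. For general $n$, Jo gave a conditional reduction to an unproved local identity [Jo]. The recent preprint [FJ] proves fundamental lemmas for a relative trace formula whose completion would give Theorem A. It also mentions work in progress carrying the result of [LM3] to other classical groups.

### What is new

Theorem A holds in all ranks, and does not assume temperedness or $L(\frac12,\Pi)\neq0$. Theorem B removes both restrictions in [LM3]: complex places and arbitrary real components are allowed. We do not treat $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n}$.

### Method

The plan resembles that of Takloo-Bighash [T]. He reads Novodvorsky's zeta integral as a Bessel functional, and pulls back both it and the Whittaker functional along an explicit lifting. He compares the two Euler products one place at a time. The resulting local identity is obtained on a dense set of tempered parameters and extended by holomorphic continuation of Jacquet integrals.

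We make a similar comparison for the Petersson product. As in [LM2], the lifting is automorphic descent instead of the theta correspondence. In the orthogonal case the zeta integral is Soudry's generalization of Novodvorsky's.

The main new step is the proof of the local identity on the dense set. We insert the local functional equation into the Whittaker–Plancherel formula, and show that its gamma factor tends to a Dirac mass. Spectral limits of this kind were used by Beuzart-Plessis to compute Plancherel measures [BP1, BP2]. For discrete series, the link between the local identity and formal degrees is due to [ILM].

## 2. Local notation and quoted results

In §§2–5, $F$ is a local field of characteristic zero with a nontrivial additive character $\psi$. Haar measures come from integral invariant forms and the self-dual measure on $F$. We write $\gamma(s,\rho)$ for the Artin factor $\gamma(s,\rho,\psi)$, and $\rho[s]$ for the twist by $|\cdot|^s$. We identify representations of general linear groups with their parameters. The letter $K$ denotes a standard maximal compact subgroup.

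We treat two cases together:

- **(O)** $G=\mathrm{SO}_{2n+1}$ and $H=\mathrm{SO}_{4n}$, with $F$ arbitrary.
- **(M)** $G=\mathrm{Mp}_{2n}$ and $H=\mathrm{Sp}_{4n}$, with $F$ archimedean. Functions on $G$ are genuine, and integrals over $N\backslash G$ mean integrals over $N\backslash\mathrm{Sp}_{2n}$.

### 2.1. The transform $A$

The group $H$ acts on a space with hyperbolic basis $e_{\pm1},\dots,e_{\pm2n}$. Let $P=\mathrm{GL}_{2n}\ltimes U$ be the stabilizer of $\langle e_1,\dots,e_{2n}\rangle$, and let $N_H$ be the standard maximal unipotent subgroup. Let $\psi_0$ be the character of $N_H$ that is trivial on $U$ and equals $\psi(\sum u_{i,i+1})$ on $N_H\cap\mathrm{GL}_{2n}$.

We identify the opposite radical $\bar U$ with the skew-symmetric matrices $y=(y_{ij})$ in case (O), and with the symmetric ones in case (M). Put $m=n+1$.

**Case (O).** Identify $\mathfrak h=\operatorname{Lie}H$ with $\wedge^2F^{4n}$ by $(a\wedge b)v=(b,v)a-(a,v)b$. Put $z=e_{-m}-e_m$ and $V_0=\langle e_{\pm1},\dots,e_{\pm n},z\rangle$, so that $G=\mathrm{SO}(V_0)$. Define unipotent groups by
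$$\operatorname{Lie}N=\langle e_i\wedge e_{\pm j}\ (i<j\le n),\ e_i\wedge z\ (i\le n)\rangle,$$
$$\operatorname{Lie}V=\langle e_{\pm i}\wedge e_{-j}\ (i<j,\ j>m)\rangle,$$
where $i,j$ are positive. Put $R=N\ltimes V$ and $Y=V\cap\bar U$.

Let $\Lambda\in\mathfrak h^*$ equal $1$ on $e_i\wedge e_{-(i+1)}$ for $1\le i<2n$, and on $e_{-m}\wedge e_{-(m+1)}$ if $n>1$. Let it vanish on the other basis vectors. Then $\psi_R(\exp X)=\psi(\Lambda X)$ is a character of $R$. On $V$ it is the Bessel character fixed by $G$, and on $N$ it is a generic character $\psi_N$. For a left $(N_H,\psi_0)$-equivariant function $f$ on $H$, put
$$A(f)(g)=\int_Yf(yg)\,\psi_R(y)^{-1}dy .$$

**Case (M).** Here $G$ covers the symplectic group of $\langle e_{\pm1},\dots,e_{\pm n}\rangle$, and $Y=\{y:y_{ij}=0\text{ for }i,j\le n\}$. We use the Fourier–Jacobi transform of [LM2, §4] and [ILM, §3], conjugated by their Weyl element $\gamma$:
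$$A(f)(g)=\int_Yf(yg)\,(\omega(yg)\Phi)(0,\dots,0,1)\,dy .$$
Here $\omega$ is their Weil representation on $\mathcal S(F^n)$. We suppress the $K$-finite vector $\Phi$ from the notation. Up to scalars of modulus one, $y$ acts by translation by $\pm(y_{im})_{i\le n}$, and a diagonal element $a$ acts by $|\det a|^{1/2}$ times a dilation.

In both cases $A(f)$ is left $(N,\psi_N)$-equivariant.

### 2.2. Representations and the normalized pairing

The $\psi_N^{-1}$-generic discrete series $\sigma_d$ of the group of rank $n_0$ correspond bijectively to the multiplicity-free sums $\phi_d=\rho_1\oplus\dots\oplus\rho_r$ of irreducible symplectic parameters, of total dimension $2n_0$. Over $p$-adic fields this is [JS]. Over $\mathbb R$ it is classical, and over $\mathbb C$ only $n_0=0$ occurs.

For unitary discrete series $\tau_1,\dots,\tau_l$ of general linear groups and $\nu\in\mathbb C^l$, put
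$$I(\nu)=\operatorname{Ind}^G(\tau_1[\nu_1]\otimes\dots\otimes\tau_l[\nu_l]\otimes\sigma_d),\qquad \phi_\nu=\phi_d\oplus\bigoplus_j\big(\tau_j[\nu_j]\oplus\tau_j^\vee[-\nu_j]\big),$$
$$\pi_\nu=\tau_1[\nu_1]\times\dots\times\tau_l[\nu_l]\times\phi_d\times\tau_l^\vee[-\nu_l]\times\dots\times\tau_1^\vee[-\nu_1].$$
In case (M) the $\tau_j$ are made genuine by the Weil factor for which (2.3) below holds. Put
$$\Omega=\{\nu:\tfrac12>\operatorname{Re}\nu_1\ge\dots\ge\operatorname{Re}\nu_l\ge0\}.$$
For $\nu\in\Omega$, the representation $\pi_\nu$ of $\mathrm{GL}_{2n}$ is irreducible and generic, with trivial central character.

Jacquet integrals attach to $\xi\in I(\nu)$ a $\psi_N^{-1}$-Whittaker function $W_\xi$, and to $\xi'\in I(\nu)^\vee$ a $\psi_N$-Whittaker function $W'_{\xi'}$. For flat sections these are entire in $\nu$. Pair $I(\nu)$ with its dual by integration over the big cell. Normalize the Whittaker functionals on the Levi subgroup so that their product is the convergent Fourier coefficient of a matrix coefficient. Then
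$$\int_N^{\rm st}\langle\xi,u\xi'\rangle\,\psi_N(u)^{-1}du=W_\xi(1)W'_{\xi'}(1).\tag{2.1}$$
This is a theorem for $p$-adic $F$, and the definition of the left side for archimedean $F$ [LM1, §2].

A *test function* is a $K$-finite element $w\in C_c^\infty(N\backslash G,\psi_N^{-1})$. Put
$$w_\nu=\sum_\xi\Big(\int_{N\backslash G}w\,W'_{\xi'}\Big)W_\xi ,$$
where $\xi,\xi'$ run over dual bases of flat sections adapted to the $K$-types. The sum is finite and entire in $\nu$.

Suppose that $I(\nu)$ is semisimple. It then has a unique generic summand. On the Whittaker models of that summand and its dual, put $[W_\xi,W'_{\xi'}]=\langle\xi,\xi'\rangle$. We have
$$[w_\nu,W']=\int_{N\backslash G}w\,W',\tag{2.2}$$
and every $K$-finite $W_\xi$ is of the form $w_\nu$.

### 2.3. The functional equation

Let $\pi$ be a representation of the form $\pi_\nu$ with $\nu\in\Omega$, and let $\phi_\pi$ be its parameter. Using the Whittaker functional of $\pi$, view the elements $f_s$ of $\operatorname{Ind}_P^H\pi[s]$ as $(N_H,\psi_0)$-equivariant functions on $H$. Put
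$$Mf(h)=\int_Uf(w_0uh)\,du,\qquad Z(W,f)=\int_{N\backslash G}W\,A(f),$$
both understood by meromorphic continuation. Here $w_0$ is a signed permutation representing the long Weyl element for $P$, chosen so that $Mf$ is again $\psi_0$-equivariant.

If $W$ belongs to a generic representation with parameter $\phi$, then
$$Z(W,Mf_s)=\kappa(s)\,\frac{\gamma(s+\frac12,\phi\otimes\phi_\pi)}{\gamma(2s,\wedge^2\phi_\pi)}\,Z(W,f_s).\tag{2.3}$$
This is due to Soudry and Kaplan [So, Ka]. The passage to Artin factors uses [JS, CST].

In case (M), $\kappa(s)=|2|^{2ns}\gamma(s,\phi_\pi)^{-1}$; see [ILM, §3]. In case (O), $\kappa(s)=|2|^{c_1s+c_2}$ with real constants $c_1,c_2$ depending only on $n$. This factor absorbs the change from the coordinates of those papers to ours, and its value will not matter.

### 2.4. The Plancherel formula

For imaginary $\nu$ and $\phi=\phi_\nu$, write $w_\phi=w_\nu$. The Whittaker–Plancherel formula states that
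$$w=\int w_\phi\,d\mu(\phi).\tag{2.4}$$
The integral is over tempered symplectic parameters, and $\mu$ is the Plancherel measure of $G$. On each component, $\phi\mapsto w_\phi$ is continuous with values in the space $\mathcal C_\theta$ of §3, for any $\theta>0$.

The map $\phi\mapsto w_\phi$ is also *rapidly decreasing*. For $p$-adic $F$, this means bounded and supported on finitely many components. For archimedean $F$, it means $O(C(\phi)^{-B})$ for all $B$, where $C(\phi)$ is one plus the norm of the infinitesimal character.

These statements are [BP1, Proposition 2.14.2]; see also [SV, §6.3]. The proof uses only Harish-Chandra's Plancherel theorem and estimates for his function $\Xi$, so it applies to $\mathrm{Mp}_{2n}(\mathbb R)$; compare [W, Ch. 15].

In [BP1], Whittaker functionals are normalized by extending $\int_N$ continuously to tempered functions. This agrees with (2.1). Indeed, by uniqueness it suffices to compare the two on sections supported in the big cell, where (2.1) is Fubini's theorem. By holomorphy it follows that $w_\nu$ is unchanged when the inducing datum is replaced by a Weyl conjugate.

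Near a multiplicity-free parameter, use the coordinates $\nu=ix$ with $x\in\mathbb R^l$. Then
$$d\mu=\mu_0\,2^{-r}\beta(\phi)\,\frac{dx}{(2\pi)^l},\qquad \beta(\phi)=\lim_{t\to0^+}t^{-l}\gamma(t,\mathrm{Sym}^2\phi),\tag{2.5}$$
where $\mu_0=1$ in case (O) and $\mu_0=|2|^{-n}$ in case (M).

The number $\beta(\phi)$ is positive. The $L$-factors involved are positive, and $\epsilon(\frac12,\mathrm{Sym}^2\phi)=1$ by Deligne's formula for orthogonal root numbers, since $\mathrm{Sp}_{2n}(\mathbb C)$ is simply connected [GR, §8], [Sc].

In case (O), (2.5) is the Hiraga–Ichino–Ikeda formula for generic representations. It is proved in [HII] for archimedean fields. For $p$-adic fields it follows from the formal degrees in [ILM] and Shahidi's formula for the $\mu$-function [Sh].

Case (M) follows by comparison with case (O). The density is the formal degree of the inducing representation divided by $|j|$, where $j$ is the composite of two opposite intertwining operators. The formal degree is $|2|^{-n_0}$ times that in case (O) [ILM, Appendix B]. Embedding in a principal series factors $j$ into rank-one terms. The roots $\varepsilon_i\pm\varepsilon_j$ give the same total contribution in both cases. Each of the other $n-n_0$ roots contributes an extra factor $|2|$ in case (M):

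- Over $\mathbb R$, the rank-one integral on weight $q$ is, up to a phase, $c_q(s)=\pi2^{1-s}\Gamma(s)/\big(\Gamma(\frac{1+s+q}2)\Gamma(\frac{1+s-q}2)\big)$. The duplication formula gives $c_{1/2}(s)c_{1/2}(-s)=2c_0(2s)c_0(-2s)$.
- Over $\mathbb C$, the rank-one term for $z^p\bar z^q$ is a constant divided by $pq$. Case (O) uses the square of the character, and $|2|=4$.

## 3. Estimates

For a diagonal element $a=(a_i)$ of $G$, $H$ or $\mathrm{GL}_{2n}$, put $\|a\|=\prod_i\max(|a_i|,|a_i|^{-1})$ and $\det a=\prod_ia_i$, with $i$ running over the positive indices. Let $\delta$ denote the modulus character of the Borel subgroup.

Let $\mathcal C_\theta$ be the space of smooth Whittaker functions on $G$, or on $\mathrm{GL}_{2n}$, such that
$$|DW(ak)|\le C_D\,\delta^{1/2}(a)\|a\|^\theta\qquad(k\in K)$$
for all right derivatives $D$. Let $\mathcal F_{c,\theta}$ be the space of smooth $(N_H,\psi_0)$-equivariant functions on $H$ such that
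$$|Df(ak)|\le C_D\,\delta_H^{1/2}(a)|\det a|^c\|a\|^\theta .$$
A family is *bounded* if the constants are uniform. For $p$-adic $F$ we take $D=1$, and require that one open subgroup fix the whole family.

We use three standard facts.

- Equivariance improves these bounds by $\prod_\alpha(1+|\alpha(a)|)^{-B}$ for any $B$, where $\alpha$ runs over the simple roots on which the character is nontrivial.
- Whittaker functions of tempered representations lie in $\mathcal C_\theta$ for all $\theta>0$.
- Integration over $N\backslash G$ pairs $\mathcal C_\theta$ with $\mathcal C_{\theta'}$, for opposite characters, when $\theta+\theta'<0$.

**Lemma 3.1.** Given $\theta<\theta'$ and $d$, there is $\eta>0$ with the following property. Let $W_z$ be a holomorphic family that is bounded in $\mathcal C_d$ for $|z-1|\le2$ and in $\mathcal C_\theta$ for $|z-1|\le1-\eta$. Then it is bounded in $\mathcal C_{\theta'}$ for $|z-1|\le1+\eta$.

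*Proof.* We may assume $d\ge\theta$. Apply Hadamard's three circles theorem to $z\mapsto DW_z(ak)$. It gives the exponent $(1-q)\theta+qd$, where $q=\log\frac{1+\eta}{1-\eta}\big/\log\frac2{1-\eta}$. This tends to $\theta$ as $\eta\to0$. ∎

**Lemma 3.2.** Let $\nu^0\in\Omega$. There is $\theta<\frac12$ such that the Whittaker functions of a $K$-finite flat section of $I(\nu)$ or $\pi_\nu$ are bounded in $\mathcal C_\theta$ for $\nu$ near $\nu^0$.

*Proof.* Suppose first that $\operatorname{Re}\nu$ is strictly dominant. Bound the integrand of the Jacquet integral by the tempered estimate on the Levi subgroup, and move the torus element to the left. What remains is a convergent Gindikin–Karpelevich integral. This gives locally uniform bounds in $\mathcal C_\theta$ for every $\theta>\operatorname{Re}\nu_1$.

On any compact set of $\nu$, Jacquet functionals are equicontinuous and the representations have uniformly moderate growth. This gives a bound in some $\mathcal C_d$. Now apply Lemma 3.1 on the lines $\nu+z\nu'$, where $\nu'$ is a small strictly dominant real vector. For $\nu$ close enough to $\nu^0$, the disc $|z-1|\le1-\eta$ maps into a fixed compact subset of the strictly dominant region. ∎

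**Lemma 3.3.** Let $\theta\ge0$.

1. The integral $A(f)$ converges absolutely for $f\in\mathcal F_{c,\theta}$. It defines a bounded map to $\mathcal C_d$, where $d$ depends only on an upper bound for $|c|+\theta$. In case (O) with unramified data, $f|_Y$ is supported on $Y(\mathcal O)$.
2. If $c>\theta$, then $A:\mathcal F_{c,\theta}\to\mathcal C_{\theta-c-1/2}$ and $M:\mathcal F_{c,\theta}\to\mathcal F_{-c,\theta}$ are given by absolutely convergent integrals and are bounded.

All bounds are locally uniform in $c$.

*Proof.* For $y\in\bar U$, let $a(y)$ be its Iwasawa torus component. Let $\Delta_j$ be the largest absolute value of a minor in the first $j$ rows of $y$, the empty minor being $1$. Taking exterior products of rows gives
$$|a(y)_j|^{-1}\asymp b_j:=\Delta_j/\Delta_{j-1}\ge1,$$
with equality for $p$-adic $F$. Put $T=\max_j(1,b_{j+1}/b_j)$.

(1) Suppose that $y_{ij}=0$ for $i\le n$ and $j\le m$. In case (O) this holds for all $y\in Y$. Choose minors $y_{I,J}$ and $y_{I',J'}$ realizing $\Delta_m$ and $\Delta_n$. Then
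$$I\subset[1,m],\quad J\subset[m,2n],\quad I'\subset[1,n],\quad J'\subset[m+1,2n].$$
The minor with rows $I\cup J'$ and columns $I'\cup J$ is block triangular, because $y_{I,I'}=0$. Hence $\Delta_{2n}\ge\Delta_m\Delta_n$, and so
$$\Delta_n\le b_{n+2}\cdots b_{2n}\le T^Cb_1\cdots b_{n-1}=T^C\Delta_{n-1}.$$
Thus $b_n\le T^C$, and therefore $b_j\le T^{C'}$ for all $j\ge n$. The first inequality now bounds $\Delta_n$ as well, so $\Delta_{2n}\le T^{C''}$.

Every entry of $y$ is bounded by $\Delta_{2n}$. The rapid decay of $f$ in the simple roots of $\mathrm{GL}_{2n}$ therefore gives
$$|f(yg)|\ll_B \mathrm h(y)^{-B}\,\mathrm h(g)^{C_B}$$
for all $B$, where $\mathrm h$ is a height function on $H$. For unramified data, $f(y)\neq0$ forces $T=1$, so $y$ is integral. This proves (1) in case (O).

In case (M), write $y=y'+y''$, where $y''$ consists of the entries $y_{im}=y_{mi}$ with $i\le n$. Apply the estimate to $f(y'\cdot y''g)$. The Schwartz function supplies rapid decay in $y''$. Derivatives are handled by the $G$-equivariance of $A$.

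(2) Conjugate $y$ past a diagonal element $a$ of $G$. The Jacobian, together with the Weil representation in case (M), contributes $|\det a|^{1-n}$ in case (O) and $|\det a|^{1/2-n}$ in case (M). The ratio $\delta_H^{1/2}(a)/\delta_G^{1/2}(a)$ is $|\det a|^{n-1/2}$ and $|\det a|^n$ respectively. Since $\|a(y)\|\asymp|\det a(y)|^{-1}$, in both cases
$$|A(f)(ak)|\ll\delta_G^{1/2}(a)|\det a|^{c+1/2}\|a\|^\theta\int_Y\delta_H^{1/2}(a(y))\,|\det a(y)|^{c-\theta}dy .$$
The group $Y$ is the intersection of $\bar N_H$ with a Weyl conjugate of $N_H$, and it lies in $\bar U$. So the last integral converges for $c>\theta$, by Gindikin–Karpelevich. Rapid decay in the simple roots of $G$ lets us replace $|\det a|$ by $\|a\|^{-1}$. The same computation over all of $\bar U$ proves the assertion for $M$. ∎

## 4. The gamma factor tends to a Dirac mass

**Proposition 4.1.** Let $\phi_\pi$ be a tempered, multiplicity-free symplectic parameter of dimension $2n$. Let $\Psi(t,\phi)$, for $0\le t\le\frac14$, be continuous and rapidly decreasing in $\phi$, uniformly in $t$. Then
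$$\lim_{t\to0^+}\int\frac{\gamma(1-t,\phi\otimes\phi_\pi)}{\gamma(1-2t,\wedge^2\phi_\pi)}\,\Psi(t,\phi)\,d\mu(\phi)=\mu_0\,\Psi(0,\phi_\pi).$$

*Proof.* Both $\phi\otimes\phi_\pi$ and $\wedge^2\phi_\pi$ are self-dual with trivial determinant. So the kernel equals
$$\mathcal K_t(\phi)=\frac{\gamma(2t,\wedge^2\phi_\pi)}{\gamma(t,\phi\otimes\phi_\pi)}.$$
Write $\phi_\pi=\bigoplus_{i=1}^r\rho_i\oplus\bigoplus_{j=1}^l(\tau_j\oplus\tau_j^\vee)$. For a tempered parameter $\rho$, the order of vanishing of $\gamma(t,\rho)$ at $t=0$ is the multiplicity of the trivial representation in $\rho$. Hence
$$\gamma(t,\wedge^2\phi_\pi)\sim\alpha t^{r+l},\qquad\gamma(t,\mathrm{Sym}^2\phi_\pi)\sim\beta t^l,$$
with $\alpha\ne0$ and $\beta=\beta(\phi_\pi)$.

*The main term.* Fix a small $\eta>0$, and consider the neighbourhood $\mathcal U=\{\phi_{ix}:|x_j|<\eta\}$ of $\phi_\pi$. On $\mathcal U$,
$$\gamma(t,\phi_{ix}\otimes\phi_\pi)=t^r\prod_j(t^2+x_j^2)\cdot g(t,x),$$
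where $g$ is continuous and nowhere zero. Setting $x=0$ shows that $g(0,0)=\alpha\beta$. The kernel $t/(t^2+x_j^2)$ tends to $\pi$ times the Dirac mass. By (2.5), the integral over $\mathcal U$ therefore tends to
$$\frac{2^{r+l}\alpha}{\alpha\beta}\cdot\mu_0\,2^{-r}\beta\cdot\frac{\pi^l}{(2\pi)^l}\,\Psi(0,\phi_\pi)=\mu_0\Psi(0,\phi_\pi).$$

*The remainder.* Put $\Sigma=\{\rho_1,\dots,\rho_r,\tau_1,\dots,\tau_l\}$. On a given component, write $\phi=\phi_d'\oplus\bigoplus_a(\tau_a'\oplus\tau_a'^\vee)$, where each $\tau'_a$ varies by unitary unramified twists.

For $\vartheta\in\Sigma$, let $J_\vartheta$ be the set of $a$ such that $\tau_a'$ or its dual equals $\vartheta[ix_a]$ with $|x_a|<\eta$. For small $\eta$ these sets are disjoint. Let $\iota_\vartheta\in\{0,1\}$ be the multiplicity of $\vartheta$ in $\phi_d'$. Cut the component into pieces according to the sets $J_\vartheta$.

The zeros of $\gamma(t,\phi\otimes\phi_\pi)$ near a piece come only from the summands just listed. On the other hand, $\mathrm{Sym}^2\phi$ contains $\tau_a'\otimes\tau_b'^\vee$, $\tau_a'\otimes\phi_d'$ and their duals, which give zeros of $\beta(\phi)$. Thus, on each piece,
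$$\frac{\beta(\phi)}{|\gamma(t,\phi\otimes\phi_\pi)|}\ll C(\phi)^{B_0}\prod_{\vartheta\in\Sigma}\Bigg(t^{-\iota_\vartheta}\prod_{a\in J_\vartheta}\frac{x_a^{2\iota_\vartheta}}{t^2+x_a^2}\prod_{\substack{a<b\\a,b\in J_\vartheta}}(x_a-x_b)^2\Bigg).$$
For archimedean $F$, the remaining gamma factors are bounded by a fixed power of $C(\phi)$, by Stirling's formula. For $p$-adic $F$ we put $C(\phi)=1$ and use compactness, since only finitely many components matter.

The integral of the factor indexed by $\vartheta$ over its variables is $O(t^{-1})$. This is clear if $\iota_\vartheta=1$. If $\iota_\vartheta=0$ and $J_\vartheta\neq\emptyset$, let $x_a$ be the variable of least absolute value. Then $(x_a-x_b)^2\le4x_b^2$ for the other $b$, so the factor is $O((t^2+x_a^2)^{-1})$. If $\iota_\vartheta=0$ and $J_\vartheta=\emptyset$, the factor is $1$.

The numerator of $\mathcal K_t$ is $O(t^{r+l})$, and $|\Sigma|=r+l$. By the rapid decay of $\Psi$, the pieces having some $\vartheta$ with $\iota_\vartheta=0$ and $J_\vartheta=\emptyset$ contribute $O(t)$ in total.

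On any other piece, the equality $\dim\phi=\dim\phi_\pi$ forces $\iota_{\rho_i}=1$, $J_{\rho_i}=\emptyset$ and $|J_{\tau_j}|=1$, with no further summands. That piece is $\mathcal U$. ∎

## 5. The local identity

Put $\kappa=|2|^{c_1/2+c_2}$ in case (O), and $\kappa=\epsilon(\frac12,\pi_\nu,\psi)=\pm1$ in case (M). In both cases $\kappa$ is independent of $\nu$. For tempered $\pi_\nu$ it equals $\mu_0\kappa(\frac12)$.

**Theorem 5.1.** Let $\nu\in\Omega$, let $f\in\operatorname{Ind}_P^H\pi_\nu[\frac12]$ be $K$-finite, and let $w$ be a test function. Then
$$\int_{N\backslash G}w\,A(Mf)=\kappa\,Z(w_\nu,f).\tag{5.1}$$

*Proof.* **Step 1: a spectral expansion.** Suppose that $\pi=\pi_\nu$ is tempered. Extend $f$ to a flat section $f_s$ with $f_{1/2}=f$. We claim that for $0<\operatorname{Re}s<\frac12$,
$$\int_{N\backslash G}w\,A(Mf_s)=\kappa(s)\int\frac{\gamma(s+\frac12,\phi\otimes\phi_\pi)}{\gamma(2s,\wedge^2\phi_\pi)}\,Z(w_\phi,f_s)\,d\mu(\phi).\tag{5.2}$$

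We have $f_s\in\mathcal F_{\operatorname{Re}s,\theta}$ for all $\theta>0$. By Lemma 3.3, the left side is holomorphic for $\operatorname{Re}s>0$. In the same region, $Z(w_\phi,f_s)$ is holomorphic in $s$ and rapidly decreasing in $\phi$, locally uniformly in $s$. In the strip $0<\operatorname{Re}s<\frac12$, the gamma factors have no zeros or poles and grow polynomially in $\phi$. So both sides are holomorphic in the strip, and it suffices to prove (5.2) for small real $s>0$.

Choose a nonzero polynomial $p$ such that $f'_z=p(z)Mf_{-z}$ is holomorphic for $|z-1|\le2$. This is a section of $\operatorname{Ind}\pi^\vee[z]$. By Lemma 3.3(1), $A(f_z')$ is bounded in some $\mathcal C_d$ on that disc. By Lemma 3.3(2), it is bounded in $\mathcal C_{-1/2}$ on every disc $|z-1|\le1-\eta$. Lemma 3.1 shows that it is bounded in $\mathcal C_{-1/4}$ on some disc $|z-1|\le1+\eta$.

Hence $A(Mf_s)\in\mathcal C_{-1/4}$ for small $s>0$. For such $s$, the continued integral $Z(w_\phi,Mf_s)$ is given by its convergent defining integral. Pair (2.4) with $A(Mf_s)$, use Fubini's theorem, and apply (2.3). This gives (5.2).

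**Step 2: a dense set of tempered parameters.** Suppose in addition that $\phi_\pi$ is multiplicity-free. Put $s=\frac12-t$ in (5.2) and let $t\to0^+$. The left side tends to the left side of (5.1). Proposition 4.1, applied to $\Psi(t,\phi)=Z(w_\phi,f_{1/2-t})$, shows that the right side tends to $\mu_0\kappa(\frac12)Z(w_\nu,f)$. So (5.1) holds on a dense open subset of $i\mathbb R^l$.

**Step 3: continuation in $\nu$.** Given $f$ at a point of $\Omega$, extend it to a family $f^{(\nu)}$ using a flat section and the Jacquet integral of $\pi_\nu$. By Lemma 3.2, near each point of $\Omega$ there is $0\le\theta<\frac12$ such that $f^{(\nu)}$ is bounded in $\mathcal F_{1/2,\theta}$ and $w_\nu$ is bounded in $\mathcal C_\theta$.

By Lemma 3.3, $A(Mf^{(\nu)})$ is bounded in some $\mathcal C_d$, and $A(f^{(\nu)})$ is bounded in $\mathcal C_{\theta-1}$. Since $2\theta-1<0$, both sides of (5.1) converge absolutely and are holomorphic near the convex set $\Omega$. They agree on $i\mathbb R^l$ by Step 2 and continuity, so they agree on $\Omega$. ∎

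The same bounds show that $Z(W,f_s)$ converges and is holomorphic near $s=\frac12$ when $W$ comes from $I(\nu)$.

**Corollary 5.2.** Suppose that $\nu\in\Omega$ and that $I(\nu)$ is semisimple. Then $A(Mf)$ lies in the $\psi_N$-Whittaker model of the dual of its generic summand. For every $K$-finite $W$ in the Whittaker model of that summand,
$$[W,A(Mf)]=\kappa\,Z(W,f).$$

*Proof.* If a test function $w$ is orthogonal to all the $W'_{\xi'}$, then $w_\nu=0$. By (5.1), $w$ is then orthogonal to $A(Mf)$. The function $A(Mf)$ is $K$-finite, and the $K$-isotypic subspaces of the model are finite-dimensional. This proves the first assertion. The second follows from (2.2) and (5.1). ∎

## 6. The Whittaker coefficient of the descent

Now $F$ is a number field and we are in case (O). For an automorphic form $\mathcal E$ on $H(\mathbb A)$ and a unipotent subgroup $Q$, write $\mathcal E^Q$ for its Fourier coefficient with respect to $\psi\circ\Lambda\circ\log$, whenever this is a character of $Q(\mathbb A)$.

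Take a $K$-finite flat section of $\operatorname{Ind}_P^H\Pi[s]$ whose Whittaker function along $\mathrm{GL}_{2n}$ is $f_s=\prod_vf_{v,s}$. For $v\notin S$, assume that $f_{v,s}$ is the spherical function $f^\circ_{v,s}$ with value $1$ at the identity. Put $f_v=f_{v,1/2}$, and let $E(f_s)$ be the Eisenstein series. We use the following known facts.

**(G1)** The limit $\mathcal E=\lim_{s\to1/2}(s-\frac12)^kE(f_s)$ exists and is square-integrable. Only the long intertwining operator contributes to its constant term along $U$ [GRS, Ch. 2]. (The other terms reflect fewer than $k$ of the distinct $\Pi_i$, and have poles of smaller order.)

**(G2)** The functions $\mathcal E^V|_{G(\mathbb A)}$ span the descent $\sigma$, which is nonzero, cuspidal, generic and irreducible [GRS, JS].

**(G3)** Suppose that the $\psi_N^{-1}$-Whittaker function of $\varphi^\vee\in\sigma^\vee$ is $\prod_vW_v$, normalized spherical outside $S$. Then, by [So] and [GRS, Ch. 10],
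$$\langle E(f_s)^V,\varphi^\vee\rangle=\frac{L^S(s+\frac12,\Pi\times\Pi)}{\Delta^S\,L^S(2s+1,\Pi,\wedge^2)}\prod_{v\in S}Z(W_v,f_{v,s}).$$
Here $1/\Delta^S$ is the volume of $\prod_{v\notin S}G(\mathcal O_v)$.

**(G4)** At each place there are inducing data with $\nu\in\Omega$ such that $\Pi_v=\pi_\nu$, the representation $I(\nu)$ is semisimple, and $\sigma_v^\vee$ is its generic summand. This follows from the local description of the lift [CKPSS, JS] and the standard module theorem [Mu, V].

Put
$$C_\Pi=\frac{\lim_{s\to1}(s-1)^kL^S(s,\Pi,\wedge^2)}{L^S(2,\Pi,\wedge^2)}\neq0 .$$
At an unramified place, $Mf^\circ_{v,s}=\frac{L(2s,\Pi_v,\wedge^2)}{L(2s+1,\Pi_v,\wedge^2)}f^\circ_{v,-s}$. So (G1) gives
$$\mathcal E^{N_H}=2^{-k}C_\Pi\prod_{v\in S}Mf_v\prod_{v\notin S}f^\circ_{v,-1/2}.\tag{6.1}$$

**Proposition 6.1.** For $g\in G(F_S)$,
$$\mathcal E^R(g)=2^{-k}C_\Pi\prod_{v\in S}A(Mf_v)(g_v).$$

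Formulas of this kind appear in [GRS, Ch. 9]. The unfolding needed here is an assumption in [Jo], so we prove it. We use the root exchange of [GRS], organized by gradings as in [GGS].

*Proof.* **Step 1: a vanishing statement.** Identify $\mathfrak h^*$ with $\mathfrak h$ by $\langle X,a\wedge b\rangle=(Xa,b)$. Let $J\in\mathfrak{gl}_{2n}$ be given by $Je_i=e_{i+1}$ for $i<2n$ and $Je_{2n}=0$. Let $\mathbb O$ be its $H$-orbit over $\bar F$. It has Jordan type $(2n,2n)$ and dimension $\dim H-4n$. This partition is very even, so conjugation by an orthogonal transformation of determinant $-1$ takes $\mathbb O$ to a different orbit of the same dimension.

Grade $\mathfrak h$ by a cocharacter with even weights. We claim:

$(*)$ If $X\in\mathfrak h_{-2}$ is not in $\overline{\mathbb O}$, then the Fourier coefficient of $\mathcal E$ along $\exp\mathfrak h_{\ge2}$ defined by $X$ vanishes.

Fix $v\notin S$ of odd residue characteristic. Since $\mathcal E$ is square-integrable, it generates under $H(F_v)$ the irreducible unramified constituent of $\operatorname{Ind}\Pi_v[\frac12]$. The Satake parameter of $\Pi_v$ has the form $\{\chi_i^{\pm1}\}_{i\le n}$. So this constituent is also a subquotient of a representation induced from a character of a Levi subgroup isomorphic to $\mathrm{GL}_2^n$.

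By [MW, I.11, I.16, II.1.3], the degenerate Whittaker functionals of such an induced representation are attached to elements in the closure of the corresponding Richardson orbit. That orbit has dimension $\dim H-4n$. Its closure contains $J$, since (6.1) is nonzero for a suitable section. Hence it is $\mathbb O$, which proves $(*)$.

**Step 2: a chain of subgroups from $R$ to $N_H$.** Say that $e_i\wedge e_j$ and $e_{-i}\wedge e_{-j}$ have *level* $i+j$. Subscripts on $\mathfrak u=\operatorname{Lie}U$, $\bar{\mathfrak u}$ and $\mathfrak y=\operatorname{Lie}Y$ refer to the level. Write $\mathfrak r=\operatorname{Lie}R=\mathfrak r^+\oplus\mathfrak y$, where $\mathfrak r^+=\mathfrak r\cap\operatorname{Lie}N_H$. Put
$$\mathfrak r_p=\mathfrak r^++\mathfrak u_{\le p}+\mathfrak y_{\ge p+2}\qquad(n+1\le p\le4n-1).$$
Then $\mathfrak r_{n+1}=\mathfrak r$ and $\mathfrak r_{4n-1}=\operatorname{Lie}N_H$. For $p\ge2n+1$, we have $\mathfrak r_p=\mathfrak h_{\ge2}$ for the grading in which $e_i$ has weight $p+1-2i$.

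Fix $p<4n-1$, and put
$$\mathfrak c=\mathfrak r^++\mathfrak u_{\le p}+\mathfrak y_{\ge p+3},\qquad\mathfrak d=\mathfrak r_p+\mathfrak r_{p+1}.$$
We check that $[\mathfrak d,\mathfrak d]\subset\mathfrak c$. Bracketing with $\mathfrak r^+$ lowers the level in $\mathfrak u$. It maps $\mathfrak y$ into $\mathfrak r$, and raises the level of the $\mathfrak y$-component.

The bracket $[\mathfrak u_{\le p+1},\mathfrak y_{\ge p+2}]$ is spanned by vectors $e_i\wedge e_{-j}$ arising from $e_i\wedge e_q$ and $e_{-j}\wedge e_{-q}$. Here $j-i>0$ is the difference of the levels. Such a vector lies in $\mathfrak r^+$ unless $j=m$. If $j=m$, then $q>m$, so $i+m\le p$, and $e_i\wedge e_{-m}=e_i\wedge z+e_i\wedge e_m$ lies in $\mathfrak c$.

By induction on $p$ and Lie's theorem, these spaces are Lie algebras of unipotent groups. We denote the groups of $\mathfrak r_p$ and $\mathfrak c$ by $R_p$ and $C$. The form $\Lambda$ vanishes on $[\mathfrak r,\mathfrak r]$, on $\mathfrak u$, and on $e_i\wedge e_{-j}$ for $j-i\ge2$. It therefore vanishes on $[\mathfrak d,\mathfrak c]$, and defines characters of $R_p$ and $R_{p+1}$.

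**Step 3: the exchange.** Put $Y'=\exp\mathfrak y_{p+2}$, so that $R_p=C\rtimes Y'$. Consider the automorphic characters $\chi$ of $R_{p+1}$ that extend the given character of $C$. They form an affine space under the dual of $\mathfrak u_{p+1}/(\mathfrak u_{p+1}\cap\mathfrak r)$. An element $\exp y\in Y'(F)$ acts on this space by translation by $\pm\langle[J,y],\cdot\rangle$.

This action is free. Indeed, with the convention $e_0=0$,
$$[J,e_{-i}\wedge e_{-j}]=-e_{-(i-1)}\wedge e_{-j}-e_{-i}\wedge e_{-(j-1)}\qquad(i<j).\tag{6.2}$$
Suppose that $0\neq y\in\mathfrak y_{p+2}$ commutes with $J$. Its term with the least $i$ must have $i=1$, so $p+2\le2n+1$. Its term with the greatest $i$ must have $j=i+1$. As $j>m$, this gives $p+2\ge2n+3$, a contradiction.

Expand $\mathcal E^C$ in an absolutely convergent Fourier series along $R_{p+1}/C$. Integrate over $Y'(F)\backslash Y'(\mathbb A)$ and unfold. This gives
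$$\mathcal E^{R_p}(h)=\sum_{\chi\bmod Y'(F)}\int_{Y'(\mathbb A)}\mathcal E^{R_{p+1},\chi}(yh)\,\psi_R(y)^{-1}dy .\tag{6.3}$$
We show that only the orbit of the character defined by $\Lambda$ contributes.

*Case $p+1\le2n$.* The map $(i,j)\mapsto(i,j+1)$ matches bases of $\mathfrak u_{p+1}/(\mathfrak u_{p+1}\cap\mathfrak r)$ and $\mathfrak y_{p+2}$. The dimensions agree, so there is only one orbit.

*Case $p+1=2n+1$.* The two dimensions are $n$ and $n-1$. By (6.2), the orbits are represented by forms $\Lambda_c$ with $c\in F$. These agree with $\Lambda$ on all basis vectors, except that
$$\Lambda_c(e_n\wedge e_m)=c,\qquad\Lambda_c(e_n\wedge e_{-m})=1+c .$$
The corresponding element $J_c\in\mathfrak h_{-2}$ satisfies $J_c^ne_1=(1+c)e_m+ce_{-m}$. Hence $(J_c^{2n}e_1,e_1)=\pm2c(1+c)$. Since $X^{2n}=0$ on $\overline{\mathbb O}$, statement $(*)$ leaves only $c=0$ and $c=-1$.

We have $J_0=J+e_{m+1}\wedge e_m$, where the second term is absent if $n=1$. That term is $\pm[J,\sum_{i=0}^{n-2}(-1)^ie_{n-i}\wedge e_{n+2+i}]$. Since $U$ is abelian, $J_0$ is $U$-conjugate to $J$.

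The element $J_{-1}$ is the conjugate of $J_0$ by the map equal to $-1$ on $V_0$ and $1$ on $V_0^\perp$. This map has determinant $-1$, so $J_{-1}\notin\overline{\mathbb O}$. Only $c=0$ remains.

*Case $p+1\ge2n+2$.* The characters are defined by $J+X$ with $X\in\bar{\mathfrak u}_{p+1}$. The orbits are the classes of $X$ modulo $[J,\bar{\mathfrak u}_{p+2}]$.

Suppose that $J+X\in\overline{\mathbb O}$. Conjugating by the centre of $\mathrm{GL}_{2n}$ shows that the whole line $J+\bar FX$ lies in $\overline{\mathbb O}$. Since $\mathbb O$ is open in its closure, $X$ lies in the tangent space $[J,\mathfrak h]$. By the gradings, $X\in[J,\bar{\mathfrak u}_{p+2}]$. So $(*)$ again leaves one orbit.

**Step 4: conclusion.** Iterating (6.3) gives
$$\mathcal E^R(g)=\int_{Y(\mathbb A)}\mathcal E^{N_H}(yg)\,\psi_R(y)^{-1}dy$$
as an iterated integral. By (6.1) and Lemma 3.3(1), it converges absolutely, and its factors outside $S$ equal $1$. ∎

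## 7. Proofs of the main theorems

**Proof of Theorem A.** Choose a factorizable section such that $\varphi=\mathcal E^V|_{G(\mathbb A)}$ is nonzero. Take $S$ large, containing the places above $2$ and $\infty$.

The Whittaker function $W'_\varphi$ of $\varphi$ is $\mathcal E^R$. Proposition 6.1 gives the first Euler product, on $G(F_S)$:
$$W'_\varphi=2^{-k}C_\Pi\prod_{v\in S}A(Mf_v).$$
Multiply (G3) by $(s-\frac12)^k$ and let $s\to\frac12$. Since $L^S(s,\Pi\times\Pi)=L^S(s,\Pi,\wedge^2)L^S(s,\Pi,\mathrm{Sym}^2)$, this gives the second:
$$\langle\varphi,\varphi^\vee\rangle=\frac{C_\Pi\,L^S(1,\Pi,\mathrm{Sym}^2)}{\Delta^S}\prod_{v\in S}Z(W_v,f_v).$$

By (G4) and Corollary 5.2, $[W_v,A(Mf_v)]=\kappa_vZ(W_v,f_v)$ at every $v\in S$. The product formula gives $\prod_{v\in S}\kappa_v=1$. Writing $[\ ,\ ]_S$ for the product of the local pairings, we obtain
$$\langle\varphi,\varphi^\vee\rangle=\frac{2^kL^S(1,\Pi,\mathrm{Sym}^2)}{\Delta^S}\,[W_{\varphi^\vee},W'_\varphi]_S .\tag{7.1}$$

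Both sides are invariant pairings between the irreducible $G(F_S)$-modules of vectors that are spherical outside $S$. They agree for one nonzero $\varphi$ and all $K$-finite $\varphi^\vee$, so they agree identically. Applying (2.1) at each place of $S$ to (7.1) gives
$$I_S(\varphi,\varphi^\vee)=\frac{2^kL^S(1,\Pi,\mathrm{Sym}^2)}{\Delta^S}\,\mathcal W(\varphi)\mathcal W^\vee(\varphi^\vee).$$
Since $G$ is adjoint, all generic characters are rationally conjugate, so our choice of $\psi_N$ loses no generality. ∎

**Proof of Theorem B.** We use the reduction of Lapid and Mao [LM2, Theorem 6.2], which states the following. At every place, the functions $A(Mf)$ span an irreducible representation, the local descent of $\Pi_v$. For $W$ in the Whittaker model of its dual,
$$Z(W,f)=c_v\,[W,A(Mf)]$$
with a constant $c_v\neq0$. The formula of Theorem B holds with its right side multiplied by $\prod_{v\in S}c_v^{-1}$.

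For finite $v$, the main theorem of [LM3] gives $c_v=\epsilon(\frac12,\Pi_v,\psi_v)$.

Let $v$ be archimedean. By (G4), $\Pi_v=\pi_\nu$ for some inducing data with $\nu\in\Omega$. The corresponding representation $I(\nu)$ of $\mathrm{Mp}_{2n}(F_v)$ is a direct sum of standard modules with almost tempered parameter. These are irreducible by [GI, Lemma 5.2], so $I(\nu)$ is semisimple. Corollary 5.2 identifies the local descent with the dual of the generic summand of $I(\nu)$, and gives
$$c_v=\kappa^{-1}=\epsilon(\tfrac12,\Pi_v,\psi_v).$$

Hence $\prod_{v\in S}c_v=\epsilon(\frac12,\Pi)$. This equals $1$, because $\Pi$ is self-dual and $L(\frac12,\Pi)\neq0$. ∎

## References

- [BP1] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, arXiv:1812.00047.
- [BP2] R. Beuzart-Plessis, *The Hiraga–Ichino–Ikeda conjecture on formal degrees for classical groups*, arXiv:2508.08470.
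- [BPC] R. Beuzart-Plessis, P.-H. Chaudouard, *The global Gan–Gross–Prasad conjecture for unitary groups II: from Eisenstein series to Bessel periods* (2023).
- [CKPSS] J. Cogdell, H. Kim, I. Piatetski-Shapiro, F. Shahidi, *Functoriality for the classical groups*, Publ. Math. IHÉS 99 (2004).
- [CST] J. Cogdell, F. Shahidi, T.-L. Tsai, *Local Langlands correspondence for $\mathrm{GL}_n$ and the exterior and symmetric square $\varepsilon$-factors*, Duke Math. J. 166 (2017).
- [FJ] *The unit and spherical Hecke fundamental lemmas for the Friedberg–Jacquet comparison*, arXiv:2611.39863.
- [FM] M. Furusawa, K. Morimoto, *On the Gross–Prasad conjecture with its refinement for (SO(5), SO(2)) and the generalized Böcherer conjecture*, Compos. Math. 160 (2024).
- [GGS] R. Gomez, D. Gourevitch, S. Sahi, *Generalized and degenerate Whittaker models*, Compos. Math. 153 (2017).
- [GI] W. T. Gan, A. Ichino, *The Shimura–Waldspurger correspondence for $\mathrm{Mp}_{2n}$*, arXiv:1705.10106.
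- [GR] B. Gross, M. Reeder, *Arithmetic invariants of discrete Langlands parameters*, Duke Math. J. 154 (2010).
- [GRS] D. Ginzburg, S. Rallis, D. Soudry, *The descent map from automorphic representations of GL(n) to classical groups*, World Scientific, 2011.
- [HII] K. Hiraga, A. Ichino, T. Ikeda, *Formal degrees and adjoint $\gamma$-factors*, J. Amer. Math. Soc. 21 (2008), with correction.
- [ILM] A. Ichino, E. Lapid, Z. Mao, *On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups*, arXiv:1404.2909.
- [Jo] Y. Jo, *Petersson inner products and Whittaker–Fourier periods on even special orthogonal and symplectic groups*, arXiv:2407.13599.
- [JS] D. Jiang, D. Soudry, *The local converse theorem for SO(2n+1) and applications*, Ann. of Math. 157 (2003); *Generic representations and local Langlands reciprocity law for $p$-adic $\mathrm{SO}_{2n+1}$*, in Contributions to automorphic forms, geometry, and number theory (2004).
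- [Ka] E. Kaplan, *Complementary results on the Rankin–Selberg gamma factors of classical groups*, J. Number Theory 146 (2015).
- [LM1] E. Lapid, Z. Mao, *A conjecture on Whittaker–Fourier coefficients of cusp forms*, arXiv:1309.3190.
- [LM2] E. Lapid, Z. Mao, *Whittaker–Fourier coefficients of cusp forms on $\widetilde{\mathrm{Sp}}_n$: reduction to a local statement*, arXiv:1401.0198.
- [LM3] E. Lapid, Z. Mao, *On an analogue of the Ichino–Ikeda conjecture for Whittaker coefficients on the metaplectic group*, arXiv:1404.2905.
- [Mo] K. Morimoto, *On Ichino–Ikeda type formula of Whittaker periods for unitary groups*, arXiv:2403.19166.
- [Mu] G. Muić, *A proof of Casselman–Shahidi's conjecture for quasi-split classical groups*, Canad. Math. Bull. 44 (2001).
- [MW] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).
- [Sc] D. Schwein, *Orthogonal root numbers of tempered parameters*, Math. Ann. 386 (2023).
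- [Sh] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups*, Ann. of Math. 132 (1990).
- [So] D. Soudry, *Rankin–Selberg convolutions for $\mathrm{SO}_{2l+1}\times\mathrm{GL}_n$: local theory*, Mem. Amer. Math. Soc. 500 (1993), and its sequels in Ann. Sci. ENS 28 (1995) and Israel J. Math. 120 (2000).
- [SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).
- [T] R. Takloo-Bighash, *Spinor $L$-functions, theta correspondence, and Bessel coefficients*, arXiv preprint, July 2004.
- [V] D. Vogan, *Gelfand–Kirillov dimension for Harish-Chandra modules*, Invent. Math. 48 (1978).
- [W] N. Wallach, *Real reductive groups II*, Academic Press, 1992; *On the Whittaker Plancherel theorem for real reductive groups*, arXiv:1705.06787.
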